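\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}

\title[Logarithmic singularities of immiscible fluids]{Logarithmic singularities on least-energy interfaces of immiscible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an energy-minimizing configuration of finitely many immiscible
fluids in a ball of $\RR^3$ whose interface approaches its tangent cone at the
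rate $1/|\log r|$, and no faster. Hence the power rate of convergence, known
for soap films and for nearly equal surface tensions, fails for general
tensions, even under the strict triangle inequalities. The interface consists
of thirty minimal surfaces, and its tangent cone is spanned by the edges of the
regular icosahedron. The surfaces are obtained from a slowly decaying solution
of a transmission problem. Their minimality is proved by a paired
sub-calibration, which relies on a cancellation in the regular pentagon.
\end{abstract}

\maketitle

\section{Introduction}

Soap films and immiscible fluids are both modelled by partitions of space that
minimize a surface energy. In a soap film all interfaces have the same tension,
whereas for fluids the tension depends on the pair in contact. Fix tensions
$\sigma_{ij}=\sigma_{ji}>0$, $1\le i\ne j\le N$. The energy of a partition
$E=(E_1,\dots,E_N)$ of an open ball $B\subset\RR^3$ into sets of finite
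perimeter is
\[
  \cE(E)=\sum_{i<j}\sigma_{ij}\,\cH^2(\partial^*E_i\cap\partial^*E_j\cap B).
\]
One usually assumes the \emph{strict triangle inequalities}
$\sigma_{ij}<\sigma_{il}+\sigma_{lj}$, so that a thin layer of a third fluid
always costs energy.

\begin{definition}
A partition of $B$ is \emph{minimizing} if no partition that agrees with it
outside a compact subset of $B$ has smaller energy. It is \emph{uniquely
minimizing} if every other such partition has larger energy. Partitions that
differ by null sets are identified.
\end{definition}

For soap films, Taylor~\cite{taylor} proved that the interface is everywhere a
$C^{1,\alpha}$ deformation of its tangent cone. In particular, its blow-ups at
scale $r$ approach the cone with an error $O(r^\alpha)$. A power rate also
holds for two-dimensional area-minimizing currents, by White~\cite{white1983},
and for stationary varifolds in $\RR^3$ near cones whose sheets meet in threes
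at equal angles, by Colombo, Edelen and Spolaor~\cite{ces}. For immiscible
fluids, existence and partial regularity were studied
in~\cite{white1996, leonardi}, and Morgan~\cite{morgan} extended the regularity
of soap bubble clusters to tensions close to $1$. To our knowledge, it has
remained open whether the power rate holds for all tensions that satisfy the
strict triangle inequalities.

For cones with smooth links, the rate is governed by Jacobi fields. Allard and
Almgren~\cite{aa} obtained a power rate when these are integrable.
Simon~\cite{simon} proved convergence without integrability, and Adams and
Simon~\cite{as} showed how a non-integrable Jacobi field can give rise to
logarithmic convergence. Recently, Chen and Lien~\cite{chenlien} realized
logarithmic rates with special Lagrangian submanifolds of $\mathbb{C}^8$ and
$\mathbb{C}^9$, and further non-integrable cones were constructed
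in~\cite{sharp}. These examples have high dimension. A smooth link in the
$2$-sphere is a great circle, so an example in $\RR^3$ with multiplicity one
must use junctions.

There are two difficulties. One is to find a degenerate junction pattern. The
other is to show that a slowly converging stationary interface minimizes the
energy. The following example illustrates why the second is delicate.

\begin{example}[See~\cite{brakke, lm}]\label{ex:paired}
Let $P_1,\dots,P_N$ be the vertices of a convex polyhedron. Assume that
$\sigma_{ij}\ge|P_i-P_j|$, with equality along the edges. Then the constant
vector fields $P_i$ form a paired calibration of the partition
\begin{equation}\label{eq:cells}
  K_i=\{x\in\RR^3 : x\cdot P_i>x\cdot P_j\ \text{for all } j\ne i\},
\end{equation}
which is therefore minimizing. But these fields calibrate every translate of
the partition as well. For each edge, the constraint $|P_i-P_j|\le\sigma_{ij}$
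is saturated at every point of space, and no margin is left to absorb a bending
of the sheets.
\end{example}

\medskip

In this paper, we show that the power rate fails. We take the polyhedron in
Example~\ref{ex:paired} to be the regular dodecahedron. Himmelmann, Schulze and
Winter~\cite{hsw} observed that it has non-trivial first-order flexes that
preserve the edge lengths and the planarity of the faces. Such a flex amounts
to a Jacobi field on the cone. In Section~\ref{sec:graphs}, we write down one of
these fields, compute the obstruction to integrating it, and obtain a slowly
converging stationary interface. The existence proof follows the strategy of
Adams and Simon, and is given in Appendix~\ref{sec:fixed}.

Most of the work lies in Section~\ref{sec:minimality}, where we prove
minimality. We use paired calibrations whose divergences satisfy inequalities,
in the spirit of the sub-calibrations of De~Philippis and Paolini~\cite{dpp}.
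As in the work of Fischer, Hensel, Laux and Simon on planar
networks~\cite{fhls}, the fields are built locally and then patched. The margin
that we can create is of order $|\log r|^{-2}$, as in the two-dimensional Hardy
inequality. The scaled curvature of the sheets is of the same order. The
argument closes because the third moments of the edge vectors of a regular
pentagon vanish, which makes the critical error smaller by one power of
$|\log r|$.

\section{Main results}\label{sec:main}

\subsection{The minimizing partition}

From now on, $P_1,\dots,P_{20}$ are the vertices of a regular dodecahedron with
unit edges, centered at the origin. The cells~\eqref{eq:cells} are separated by
the cone $C$ over the edges of the dual icosahedron. It consists of $30$ planar
sectors, which meet five at a time along $12$ rays. We place two of the rays on
the vertical axis. The other ten then have latitudes $\pm\beta$, where
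$\beta=\arctan\frac12$.

We consider tensions such that
\begin{equation}\label{eq:tensions}
  \sigma_{ij}=1 \text{ if $P_iP_j$ is an edge},\qquad
  \sigma_{ij}>|P_i-P_j| \text{ otherwise}.
\end{equation}
We will see in Section~\ref{sec:examples} that this is compatible with the
strict triangle inequalities. Write $B_r$ for the ball of radius $r$ about the
origin.

\begin{theorem}\label{thm:main}
Assume~\eqref{eq:tensions}. For sufficiently small $\rho>0$, there is a
uniquely minimizing partition $(\Omega_1,\dots,\Omega_{20})$ of $B_\rho$ with
the following properties.
\begin{itemize}
  \item Its interface $\Sigma$ consists of $30$ minimal surfaces, one between
    $\Omega_i$ and $\Omega_j$ for each edge $P_iP_j$.
  \item These surfaces meet five at a time along $12$ curves that issue from
    the origin.
  \item As $r\to0$, the sets $r^{-1}\Omega_i$ converge to $K_i$. So $C$ is the
    unique tangent cone of $\Sigma$ at the origin.
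\end{itemize}
\end{theorem}

\subsection{The singularity}

We write $a\asymp b$ if $a/b$ stays between two positive constants.

\begin{theorem}\label{thm:rate}
The partition in Theorem~\ref{thm:main} can be chosen so that, as $r\to0$:
\begin{itemize}
  \item Ten of the singular curves cross $\partial B_r$ at the latitudes
    \[
      \pm\Big(\beta-\frac{4\arctan 2+o(1)}{3\,|\log r|}\Big).
    \]
  \item The Hausdorff distance between $r^{-1}\Sigma\cap\partial B_1$ and
    $C\cap\partial B_1$ is $\asymp|\log r|^{-1}$.
  \item The area excess satisfies
    $r^{-2}\cH^2(\Sigma\cap B_r)-\cH^2(C\cap B_1)\asymp|\log r|^{-3}$.
\end{itemize}
In particular, none of these quantities converges at a power rate, and the ten
curves are not $C^{1,\alpha}$ arcs up to the origin for any $\alpha>0$.
\end{theorem}

\begin{remark}
Our tensions are special. We make no claim about generic tensions, and we do
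not know the least number of fluids for which this behavior occurs.
\end{remark}

\section{Examples}\label{sec:examples}

We list some settings to which the theorems apply.

\begin{itemize}
  \item Let $d_{ij}$ be the distance in the edge graph of the dodecahedron, and
    \[
      \sigma_{ij}=\tfrac12\big(|P_i-P_j|+d_{ij}\big).
    \]
    No three vertices are collinear. So~\eqref{eq:tensions} and all the strict
    triangle inequalities hold.

  \item Any number $N>20$ of fluids is possible. Give all pairs that involve an
    extra fluid a common tension, larger than all the previous ones. Replacing
    the extra fluids by the first fluid never increases the energy, so our
    partition remains minimizing.

  \item The partition is in particular minimizing among competitors with the
    same volumes. By slicing, its product with $\RR^{n-3}$ is minimizing for
    every $n>3$.

  \item All the sheets of $\Sigma$ have tension $1$. So $\Sigma$ is also a
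    stationary varifold of multiplicity one in a Euclidean ball of $\RR^3$,
    which converges logarithmically to a tangent cone of multiplicity one.
\end{itemize}

\section{Minimal graphs}\label{sec:graphs}

We keep all the symmetries of $C$ that preserve the vertical axis. Ten sheets
of $C$ lie in vertical mirror planes, and they will remain flat. The other
twenty will be displaced vertically.

\subsection{Two sectors}

The sheets of $C$ have opening angle $2\omega=\arctan2$. So
\begin{equation}\label{eq:angles}
  \cos2\omega=\sin\omega\cos\omega=\sin\beta=\frac{1}{\sqrt5},\qquad
  \cos\beta=\frac{2}{\sqrt5}.
\end{equation}
Let $q$ be the unit vector along a ray of $C$ of latitude $\beta$, placed at
longitude $0$. Five sheets meet along $q$: a vertical one, two on the side of
positive longitudes, and the mirror images of these two. Cut each of the two
along its bisector, and keep the half adjacent to $q$. We obtain two sectors of
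angle $\omega$.
\begin{itemize}
  \item $S_1$ ends orthogonally on the vertical mirror plane of longitude $\pi/5$.
  \item $S_2$ ends on the horizontal ray of longitude $\pi/10$. The half-turn
    about this ray is a symmetry of $C$.
\end{itemize}
The non-vertical sheets of $C$ are made of the symmetric copies of $S_1$ and $S_2$.

In the plane of $S_l$, we use Cartesian and polar coordinates in which
$q=(1,0)$ and $S_l=\{0\le\theta\le\omega\}$. Let $T_l$ be the orthogonal
projection of the vertical unit vector $e_3$ to this plane. Then $T_1$ is
parallel, and $T_2$ orthogonal, to the ray $\theta=\omega$. Since
$T_l\cdot q=\sin\beta$, we get from~\eqref{eq:angles}
\[
  T_1=\sin\omega\,(\cos\omega,\sin\omega),\qquad
  T_2=\cos\omega\,(\sin\omega,-\cos\omega).
\]
Put $m_l=1-|T_l|^2$, so that $m_1=\cos^2\omega$ and $m_2=\sin^2\omega$.

\subsection{The equations}

The surface $x\mapsto x+u_l(x)e_3$, $x\in S_l$, has area element
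$J_l(\nabla u_l)$, where
\[
  J_l(\zeta)=\sqrt{(1+T_l\cdot\zeta)^2+m_l|\zeta|^2}.
\]
Define $A_l(\zeta)=\nabla J_l(\zeta)-T_l=m_l\zeta+O(|\zeta|^2)$. We impose the
following conditions.
\begin{description}
  \item[Minimal surface equation] For $l=1,2$,
    \begin{equation}\label{eq:mse}
      \dv A_l(\nabla u_l)=0.
    \end{equation}
  \item[Reflection condition] On $\theta=\omega$,
    \begin{equation}\label{eq:reflect}
      \partial_\theta u_1=0,\qquad u_2=0.
    \end{equation}
  \item[Junction condition] On $\theta=0$,
    \begin{equation}\label{eq:junction}
      u_1=u_2,\qquad
      A_1(\nabla u_1)\cdot e_\theta+A_2(\nabla u_2)\cdot e_\theta=0.
    \end{equation}
\end{description}

By~\eqref{eq:reflect}, the two surfaces extend smoothly, by reflection in a
plane and by a half-turn respectively. By~\eqref{eq:junction}, they share a
boundary curve $\Gamma$ in the plane of longitude $0$. Their mirror images end
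on $\Gamma$ too, and so does the flat sheet between $\Gamma$ and the upper half
of the axis.

\begin{lemma}\label{lem:balance}
The inward unit conormals of these five sheets sum to zero along $\Gamma$.
\end{lemma}

\begin{proof}
Let $\eta$ denote a conormal and $d\ell$ the length element of $\Gamma$.
Computing the boundary term of the first variation of area under vertical
displacements in two ways, we find
$e_3\cdot\eta\,d\ell=\nabla J_l\cdot e_\theta\,dr$ for the two graphs. For the
flat sheet, $e_3\cdot\eta\,d\ell=\cos\beta\,dr$. By~\eqref{eq:junction}, the sum
of the five terms is
\[
  \big(2\sin^2\omega-2\cos^2\omega+\cos\beta\big)\,dr=0.
\]
By symmetry, the sum of the conormals lies in the mirror plane. It is
horizontal and orthogonal to the non-vertical curve $\Gamma$, so it vanishes.
\end{proof}

\subsection{The force}

Define $\varphi=(\varphi_1,\varphi_2)$ by
\[
  \varphi_1(\theta)=\frac{\cos(\omega-\theta)}{\cos\omega},\qquad
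  \varphi_2(\theta)=\frac{\sin(\omega-\theta)}{\sin\omega}.
\]
For a small constant $s$, the functions $u_l=-sr\varphi_l$ are linear. They
satisfy all the conditions above, except for the second equation
in~\eqref{eq:junction}. We call its left-hand side the \emph{force} $R(s)$.

The gradient of $r\varphi_l$ is parallel to $T_l$. If $p=|T_l|$, then
$A_l(\lambda T_l/p)=h(p,\lambda)\,T_l/p$, where
\[
  h(p,\lambda)=\frac{p+\lambda}{\sqrt{1+2p\lambda+\lambda^2}}-p
  =(1-p^2)\Big(\lambda-\frac32p\lambda^2\Big)+O(\lambda^3).
\]
Therefore
\begin{equation}\label{eq:force}
\begin{split}
  R(s)&=\sin\omega\;h\Big(\sin\omega,\frac{-s}{\cos\omega}\Big)
       -\cos\omega\;h\Big(\cos\omega,\frac{-s}{\sin\omega}\Big)\\
      &=\frac32(\cos^2\omega-\sin^2\omega)s^2+O(s^3)
       =\frac{3}{2\sqrt5}\,s^2+O(s^3).
\end{split}
\end{equation}
The linear terms cancel, so $\varphi$ is a Jacobi field. The quadratic term
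does not, so the deformed cones are out of balance. We compensate by letting
$s$ vary with the scale. For pairs of functions on $[0,\omega]$, write
$\langle v,w\rangle=\sum_l m_l\int_0^\omega v_lw_l\,d\theta$.

\begin{proposition}\label{prop:slow}
Let $k\ge2$ be an integer, and put $t=-\log r$. For small $r$, the
system~\eqref{eq:mse}--\eqref{eq:junction} has a solution
\[
  u_l=r\big(-s(t)\varphi_l(\theta)+w_l(t,\theta)\big),\qquad
  \langle w(t,\cdot),\varphi\rangle=0,
\]
such that
\[
  s(t)=\frac{4\sqrt5\,\omega}{3t}+O\Big(\frac{\log t}{t^2}\Big),\qquad
  -s'(t)\asymp t^{-2}.
\]
Moreover, $w$ and all the derivatives of $s$ and $w$ of orders $1,\dots,k$ are
$O(t^{-2})$.
\end{proposition}

The proof is in Appendix~\ref{sec:fixed}.

\subsection{Nature of the singularity}

Fix a large $k$. Let $\Sigma$ be the union of the symmetric copies of the two
graphs and of the flat sheet. On each fixed spherical shell, the sheets of
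$r^{-1}\Sigma$ converge to those of $C$ in $C^1$ up to the boundary. Distinct
sheets of $C$ meet only along common rays, at non-zero angles. So for small
$\rho$, the set $\Sigma$ cuts $B_\rho$ into regions $\Omega_1,\dots,\Omega_{20}$
with the three properties listed in Theorem~\ref{thm:main}. The conormals sum
to zero along all twelve curves, by Lemma~\ref{lem:balance} and, on the axis,
by symmetry.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Write $v=-s\varphi+w$. The curve $\Gamma$ is $r\mapsto r(q+v_1(t,0)e_3)$. Its
latitude is
\[
  \beta-s\cos\beta+O(t^{-2})=\beta-\frac{8\omega+o(1)}{3t},
\]
which proves the first statement. The relative displacement of every sheet is
$O(s)$, and along the bisector $\theta=\omega$ of the first graph the relative
distance to $C$ is $\asymp s$. This proves the second.

Since $\Sigma$ is stationary, the monotonicity formula identifies the area
excess with $\int_{\Sigma\cap B_r}|x^\perp|^2|x|^{-4}\,d\cH^2$. The flat sheets
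do not contribute. On the graphs, $x^\perp=r\,\partial_tv_l\,e_3^\perp$, and
$|e_3^\perp|^2\to m_l$. By orthogonality,
\[
  \langle v_t,v_t\rangle=(s')^2\langle\varphi,\varphi\rangle
  +\langle w_t,w_t\rangle\asymp t^{-4}.
\]
Integration in $t$ gives the third statement.
\end{proof}

\section{Minimality}\label{sec:minimality}

It remains to prove that $(\Omega_i)$ is uniquely minimizing. We decrease
$\rho$ whenever necessary.

For an oriented edge $e=(i,j)$ of the dodecahedron, put $\nu_e=P_i-P_j$ and
$f_e(x)=\nu_e\cdot x$. Let $C_e$ and $\Sigma_e$ be the corresponding sheets of
$C$ and $\Sigma$, with their boundaries but without the origin. For any family
$(X_i)$ indexed by the vertices, we write $X_e=X_i-X_j$. Conversely, a family
$(X_e)$ that changes sign with the orientation of $e$ has this form if its sum
around each face is zero.

\subsection{The calibration conditions}

\begin{proposition}\label{prop:calibration}
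There are bounded $C^1$ vector fields $X_1,\dots,X_{20}$ on
$B_\rho\setminus\{0\}$, with integrable divergences, such that
\begin{enumerate}
  \item $|X_i-X_j|\le\sigma_{ij}$ for all $i\ne j$;
  \item for each edge $e=(i,j)$, the restriction of $X_e$ to $\Sigma_e$ is the
    unit normal that points into $\Omega_i$;
  \item $\dv X_j>\dv X_i$ in $\Omega_j$ for all $i\ne j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be a competitor. Up to an $\cH^2$-null set, each point of
$\partial^*E_i$ lies on exactly one other $\partial^*E_j$, and the two normals
are opposite~\cite[Section 4.4]{afp}. Hence, by (1),
\[
  \Phi(E):=\sum_i\int_{B_\rho}X_i\cdot D\mathbf 1_{E_i}\le\cE(E).
\]
By (2), $\Phi(\Omega)=\cE(\Omega)$. The functions
$\mathbf 1_{E_i}-\mathbf 1_{\Omega_i}$ have compact support, so we may integrate
by parts. The origin does not contribute, because the fields are bounded. We
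obtain
\[
  \cE(E)-\cE(\Omega)\ge\Phi(E)-\Phi(\Omega)
  =\sum_{i\ne j}\int_{\Omega_j\cap E_i}(\dv X_j-\dv X_i).
\]
By (3), this is positive unless $E=\Omega$ almost everywhere.
\end{proof}

The rest of the section proves Proposition~\ref{prop:calibration}. From now on,
$t=-\log|x|$ and $s=s(t)$. We write $g=O_d(t^{-a})$ if
\[
  |D^jg|\le \mathrm{const}\cdot|x|^{d-j}t^{-a}
\]
for all $j$ up to a fixed order, and similarly for functions along a curve.
Each step below costs a bounded number of derivatives, and three are needed at
the end. We take $k$ in Proposition~\ref{prop:slow} large enough for this.

\subsection{The leading terms}

Extend each sheet slightly beyond its boundary, by extending $w$ in $\theta$
with the same bounds. The extension need not be minimal. Let $F_e$ be the signed
distance to the extended sheet, positive towards $\Omega_i$, and let
$n_e=\nabla F_e$. They are defined near the origin in a fixed conical
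neighborhood of $C_e$.

At each scale, Proposition~\ref{prop:slow} places the sheet within $O(t^{-2})$
of a plane through the origin that depends smoothly on $s$. So there is a
constant vector $\dot\nu_e\perp\nu_e$ such that
\begin{equation}\label{eq:F}
  F_e=(\nu_e+s\dot\nu_e)\cdot x+O_1(t^{-2}).
\end{equation}
Consequently,
\begin{equation}\label{eq:n}
  n_e=\nu_e+s\dot\nu_e+O_0(t^{-2}),\quad D^2F_e=O_{-1}(t^{-2}),\quad
  x\cdot n_e=F_e+O_1(t^{-2}).
\end{equation}

Each face of the dodecahedron corresponds to a singular curve $\Gamma$. Orient
its five edges cyclically. Rotating the conormals by a right angle about
$\Gamma$, we find
\begin{equation}\label{eq:sum}
  \sum_e n_e=0\quad\text{on }\Gamma.
\end{equation}
Letting $t\to\infty$ in~\eqref{eq:n} gives $\sum_e\dot\nu_e=0$. Hence
$\dot\nu_e=\dot P_i-\dot P_j$ for some constant vectors $\dot P_i$. Moreover,
the five vectors $\nu_e$ are equally spaced on a circle. A homogeneous cubic
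polynomial on a circle has only first and third harmonics, so
\begin{equation}\label{eq:pentagon}
  \sum_e\nu_e\otimes\nu_e\otimes\nu_e=0.
\end{equation}

Now consider the fields
\[
  Z_e=\frac{f_e\,(x-f_e\nu_e)}{|x|^2},\qquad\text{which satisfy}\qquad
  Z_e\cdot\nu_e=0,\qquad \dv Z_e=\frac{2f_e^3}{|x|^4}.
\]
By~\eqref{eq:pentagon}, they sum to zero around each face. So $Z_e=Z_i-Z_j$,
with $Z_i$ smooth and homogeneous of degree $0$. Define
\[
  X_i^\circ=P_i+s\dot P_i+\frac{Z_i}{2t}.
\]
For each edge, we have
\begin{equation}\label{eq:leading}
  |X_e^\circ|^2=1+O_0(t^{-2}),\qquad
  \dv X_e^\circ=\frac{f_e^3}{t|x|^4}+O_{-1}(t^{-2}).
\end{equation}

Near a sheet, we need the terms of order $t^{-2}$ as well. We use the model
\[
  N_e=\Big(1-\frac{3F_e^2}{16\,t^2|x|^2}\Big)n_e+F_eY_e,\qquad
  Y_e=\frac{x-(x\cdot n_e)n_e}{2t|x|^2}.
\]
By~\eqref{eq:F} and~\eqref{eq:n}, $N_e=X_e^\circ+O_0(t^{-2})$. Since
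$Y_e\perp n_e$ and $|Y_e|\le1/(2t|x|)$,
\begin{equation}\label{eq:length}
  |N_e|^2\le1-\Big(\frac18-O(t^{-2})\Big)\frac{F_e^2}{t^2|x|^2}.
\end{equation}
The sheet $\Sigma_e$ is minimal. So on $\Sigma_e$ we have $\dv n_e=0$ and
$\partial_{n_e}\dv n_e=-|D^2F_e|^2$. There we also have
\[
  \dv Y_e=\frac{(x\cdot n_e)^2}{t|x|^4}
  +\frac{|x|^2-(x\cdot n_e)^2}{2t^2|x|^4}
  =\frac{1}{2t^2|x|^2}+O_{-2}(t^{-5}).
\]
As $\frac12-\frac38=\frac18$, it follows that
\begin{equation}\label{eq:divN}
  \dv N_e=0,\qquad
  \nabla\dv N_e=\frac{n_e}{8t^2|x|^2}+O_{-2}(t^{-4})\qquad\text{on }\Sigma_e.
\end{equation}

\subsection{Matching along the singular curves}

Around a face, the models $N_e$ do not sum exactly to zero. We now correct them
without losing the two margins $\frac18$.

\begin{lemma}\label{lem:match}
Consider a face of the dodecahedron. In a sufficiently narrow cone around the
corresponding ray of $C$, and for small $|x|$, there are five fields
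\begin{equation}\label{eq:form}
  X_e=N_e+F_ea_e+F_e^2b_e
\end{equation}
such that $\sum_eX_e=0$, $|X_e|\le1$, and
\begin{equation}\label{eq:ab}
\begin{gathered}
  a_e=O_{-1}(t^{-3}),\qquad a_e\cdot n_e=0,\qquad b_e=O_{-2}(t^{-2}),\\
  b_e\cdot n_e=O(|x|^{-2}t^{-3})\quad\text{on }\Sigma_e.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the singular curve, with unit tangent $\tau$ and curvature
vector $\kappa$. We use the following fact at each point of $\Gamma$.
\begin{itemize}
  \item[$(*)$] For $d=1,2$, the fields $z\mapsto\sum_e(n_e\cdot z)^dc_e$ with
    $c_e\perp n_e$ are exactly the divergence-free homogeneous polynomial fields
    of degree $d$ that are constant in the direction $\tau$.
\end{itemize}
Indeed, a field of the latter kind is $p\,\tau+\tau\times\nabla\psi$, where $p$
and $\psi$ are forms on $\tau^\perp$ of degrees $d$ and $d+1$. The five vectors
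$n_e$ are pairwise non-parallel, so the powers $(n_e\cdot z)^m$ span the forms of
degree $m$ for $m\le4$. This gives one inclusion, and the other is immediate. We
always choose the coefficients of least norm, which depend smoothly on the data.

Put $V=\sum_eN_e$. Then $V=O_0(t^{-2})$, and $V=0$ on $\Gamma$
by~\eqref{eq:sum}. We remove $V$ order by order.

\emph{First order.} Along $\Gamma$, the matrix $DV$ annihilates $\tau$, and it
is trace-free by~\eqref{eq:divN}. We claim that it is $O_{-1}(t^{-3})$. We have
\[
  DV=\sum_eD^2F_e+\sum_eY_e\otimes n_e\quad\text{on }\Gamma.
\]
The second sum is $O_{-1}(t^{-3})$ by~\eqref{eq:n} and~\eqref{eq:sum}. The first
sum is symmetric, and it annihilates $\tau$, as one sees by
differentiating~\eqref{eq:sum}. So it suffices to evaluate it on $z\perp\tau$.
Since $F_e$ vanishes on $\Gamma$, we have $D^2F_e(\tau,\tau)=-\kappa\cdot n_e$.
In particular, $\kappa=O_{-1}(t^{-2})$. The Hessian $D^2F_e$ annihilates $n_e$
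and is trace-free on $\Sigma_e$, so
\[
  \sum_eD^2F_e(z,z)=\sum_e(\kappa\cdot n_e)\big((\tau\times n_e)\cdot z\big)^2.
\]
This is a contraction of $\sum_en_e\otimes n_e\otimes n_e$, which is
$O_0(t^{-1})$ by~\eqref{eq:pentagon}. The claim follows.

By $(*)$, there are vectors $a_e=O_{-1}(t^{-3})$ along $\Gamma$, with
$a_e\perp n_e$ and $\sum a_e\otimes n_e=-DV$. Extend them by the nearest point
projection to $\Gamma$, and then project them to $n_e^\perp$ at every point. The
field $V_1=V+\sum F_ea_e$ is $O_0(t^{-2})$, and it vanishes on $\Gamma$ together
with its derivative.

\emph{Second order.} At a point of $\Gamma$, the quadratic Taylor polynomial $Q$
of $V_1$ is constant in the direction $\tau$, and
$\dv Q(z)=z\cdot\nabla\dv V_1$. The leading terms in~\eqref{eq:divN} cancel
by~\eqref{eq:sum}. So $\nabla\dv V_1=O_{-2}(t^{-3})$ along $\Gamma$, and this
vector is orthogonal to $\tau$. Choose scalars $\gamma_e=O_{-2}(t^{-3})$ with
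$2\sum\gamma_en_e=-\nabla\dv V_1$. Then $Q+\sum\gamma_e(n_e\cdot z)^2n_e$ is
divergence-free. By $(*)$, it equals $-\sum(n_e\cdot z)^2c_e$, with
$c_e\perp n_e$ and $c_e=O_{-2}(t^{-2})$. Extend $\gamma_e$ by the nearest point
projection, and $c_e$ in the same way as $a_e$. Then
\[
  V_2=V_1+\sum_eF_e^2(c_e+\gamma_en_e)
\]
is $O_0(t^{-2})$, and it vanishes on $\Gamma$ together with two derivatives.

\emph{Remainder.} Use two of the functions $F_e$, say $F$ and $F'$, as
coordinates transverse to $\Gamma$. By Taylor's formula, $V_2$ is a combination
of the four cubic monomials in $F$ and $F'$, with coefficients $O_{-3}(t^{-2})$.
Likewise $F_e=p_eF+p_e'F'$, where $p_e$ and $p_e'$ are within $O_0(t^{-1})$ of
their constant values for the cone. So four of the cubes $F_e^3$ are related to
the four monomials by a uniformly invertible matrix. Hence
$V_2=-\sum F_e^3g_e$ with $g_e=O_{-3}(t^{-2})$.

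Put $b_e=c_e+\gamma_en_e+F_eg_e$. Then $\sum X_e=0$ and~\eqref{eq:ab} holds.
Finally, split $X_e$ into its components along and orthogonal to $n_e$. With
$\delta=|F_e|/|x|$, we obtain
\[
  |X_e|^2\le1-\frac{\delta^2}{t^2}\Big(\frac18-\frac{M}{t}-M\delta\Big)
\]
for a constant $M$. This is at most $1$ after we restrict to a narrower cone and
to smaller $|x|$.
\end{proof}

\subsection{Patching}

For a unit vector $\xi$, let $\Pi(\xi)$ be the vertex, edge or face of the
dodecahedron on which $P\mapsto\xi\cdot P$ is maximal. Then $\xi\in C_e$ exactly
when $e\subset\Pi(\xi)$. Choose a narrow open cone $U$ around $\xi$ whose
closure meets only these sheets $C_e$. We define fields
$X_i^U=X_i^\circ+O_0(t^{-2})$ on $U$ as follows.

Start with $X_j^U=X_j^\circ$ at one vertex of $\Pi(\xi)$. If $\Pi(\xi)$ is an
edge $e$, define the field at its other vertex by $X_e^U=N_e$. If it is a face,
define the fields at its other vertices by Lemma~\ref{lem:match}. In all cases,
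$|X_e^U|\le1$ for $e\subset\Pi(\xi)$.

Next, order the vertices so that those of $\Pi(\xi)$ come first, and assign each
edge not in $\Pi(\xi)$ to its later endpoint. The three edges at a vertex of the
dodecahedron are linearly independent. So the map from the positions of the
vertices outside $\Pi(\xi)$ to the squared lengths of the edges not in
$\Pi(\xi)$ has a block triangular, surjective differential at $(P_i)$. If we put
these vertices at $X_i^\circ$, the squared lengths are $1+O_0(t^{-2})$
by~\eqref{eq:leading}. By the Implicit Function Theorem, a correction of size
$O_0(t^{-2})$ makes all of them equal to $1$. This defines the remaining $X_i^U$.

Cover the unit sphere by finitely many such cones. Take a subordinate smooth
partition of unity $(\chi_U)$, homogeneous of degree $0$, and put
\[
  X_i=\sum_U\chi_UX_i^U=X_i^\circ+O_0(t^{-2}).
\]
These fields are bounded, and their divergences are $O(1/|x|)$. By convexity,
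$|X_e|\le1$ for each edge. For the other pairs, $|X_i-X_j|$ tends to
$|P_i-P_j|<\sigma_{ij}$ at the origin. This proves (1) in
Proposition~\ref{prop:calibration}.

For small $|x|$, the sheet $\Sigma_e$ meets the support of $\chi_U$ only if
$e\subset\Pi(\xi)$. So near $\Sigma_e$, the field $X_e$ has the
form~\eqref{eq:form}, with coefficients that satisfy~\eqref{eq:ab}. This proves
(2). Together with~\eqref{eq:divN}, it also gives
\begin{equation}\label{eq:divX}
  \dv X_e=0,\qquad
  t^2|x|^2\,\nabla\dv X_e=\tfrac18\nu_e+O(t^{-1})\qquad\text{on }\Sigma_e.
\end{equation}

\subsection{Comparing the divergences}

We finally prove (3). Fix $i\ne j$. As $x\to0$ in $\Omega_j$, the direction of
$x$ accumulates only in $\overline{K_j}$. By compactness, it suffices to prove
the inequality for small $x\in\Omega_j$ in a narrow cone around each unit vector
$\xi\in\overline{K_j}$. Note that $P_j\in\Pi(\xi)$.

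Suppose first that $P_i\notin\Pi(\xi)$. There is an edge path from $P_j$ to
$P_i$ along which $\xi\cdot P$ is non-increasing and not constant. Along this
path, $\sum_ef_e(\xi)^3>0$. By~\eqref{eq:leading}, the term of order $t^{-1}$ in
$\dv X_j-\dv X_i$ is positive near $\xi$, and it dominates the error.

Suppose now that $P_i\in\Pi(\xi)$. For each $e\subset\Pi(\xi)$, write
\[
  \dv X_e=\frac{F_e^3}{t|x|^4}+W_e.
\]
By~\eqref{eq:F} and~\eqref{eq:leading}, $W_e=O_{-1}(t^{-2})$.
By~\eqref{eq:divX}, $W_e$ vanishes on $\Sigma_e$. Given $\varepsilon>0$,
\eqref{eq:divX} and the bound on $D^2W_e$ imply that
\begin{equation}\label{eq:gradW}
  \big|t^2|x|^2\,\nabla W_e-\tfrac18\nu_e\big|<\varepsilon
\end{equation}
for small $x$ in a sufficiently narrow cone around $\xi$. There are two cases.

\begin{description}
  \item[$e=(j,i)$ is an edge] Then $F_e(x)>0$. We join $\Sigma_e$ to $x$ by a
    short path, parametrized by $F_e$, with bounded speed. If $\Pi(\xi)=e$, we
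    take the normal segment. If $\Pi(\xi)$ is a face, let $e'$ be its other edge
    issuing from $j$. Locally,
    \[
      \Omega_j=\{F_e>0,\ F_{e'}>0\},\qquad
      \Sigma_e=\{F_e=0,\ F_{e'}\ge0\},
    \]
    and we take the path on which $F_{e'}$ and $x\cdot\xi$ are constant. The
    velocity has component $1+o(1)$ along $\nu_e$. So $W_e$ increases along the
    path by~\eqref{eq:gradW}, and $\dv X_e(x)>0$.

  \item[$P_jP_i$ is a diagonal of the face $\Pi(\xi)$] Let $e=(j,l)$ and
    $e''=(l,i)$ be the two edges that join its endpoints. Let $x_0$ be the point
    of the singular curve $\Gamma$ nearest to $x$. The unit vector along $x-x_0$
    is within $o(1)$ of the closed planar wedge
    \[
      \{z\perp\xi : z\cdot P_j\ge z\cdot P\text{ for all }P\in\Pi(\xi)\}.
    \]
    On the unit vectors of this wedge, $z\cdot(P_j-P_i)$ has a positive lower
    bound. The function $F_e+F_{e''}$ vanishes at $x_0$ and has gradient
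    $P_j-P_i+o(1)$. So it is positive at $x$, and hence so is
    $F_e^3+F_{e''}^3$. By~\eqref{eq:gradW}, the same argument shows that
    $W_e+W_{e''}>0$ at $x$. Therefore
    $\dv X_j-\dv X_i=\dv X_e+\dv X_{e''}>0$.
\end{description}

This completes the proof of Proposition~\ref{prop:calibration}. \qed

\appendix

\section{Using the Fixed Point Theorem}\label{sec:fixed}

We prove Proposition~\ref{prop:slow}. Here $t=-\log r$ again, and
$\|\cdot\|_{j,t}$ denotes the $C^{j,1/2}$ norm on $[t,t+1]$ or on
$[t,t+1]\times[0,\omega]$.

Put $u_l=rv_l$, so that
$\nabla u_l=(v_l-\partial_tv_l)e_r+\partial_\theta v_l\,e_\theta$. After
multiplication by $r/m_l$, equation~\eqref{eq:mse} and the second equation
in~\eqref{eq:junction} become
\[
  Lv+\mathcal N(v)=0,\qquad \mathcal Bv+\mathcal N_0(v)=0,
\]
where
\[
  Lv=v_{tt}-2v_t+v+v_{\theta\theta},\qquad
  \mathcal Bv=(m_1\partial_\theta v_1+m_2\partial_\theta v_2)|_{\theta=0}.
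\]
The term $\mathcal N$ is a smooth function of $\theta$ and of the $2$-jet of $v$,
and $\mathcal N_0$ is a smooth function of the $1$-jet. Both vanish to second
order at the zero jet. The remaining conditions are linear:
\begin{equation}\label{eq:linearbc}
  v_1=v_2\ \text{ at }\theta=0,\qquad
  \partial_\theta v_1=v_2=0\ \text{ at }\theta=\omega.
\end{equation}

\begin{lemma}[Linear problem]\label{lem:linear}
Let $T\ge2$ and $\varpi(t)=\max(t,T)^{-2}$. Suppose that
$\|G\|_{k-2,t}+\|g\|_{k-1,t}\le\varpi(t)$ for all $t\in\RR$. Then there is a
unique bounded $w$ on $\RR\times[0,\omega]$ that satisfies~\eqref{eq:linearbc}
and
\[
  Lw=G-\frac{\langle G,\varphi\rangle+g}{\omega}\,\varphi,\qquad
  \mathcal Bw=g,\qquad\langle w,\varphi\rangle=0.
\]
Moreover $\|w\|_{k,t}\le M_0\varpi(t)$, with $M_0$ independent of $T$.
\end{lemma}

\begin{proof}
With the conditions~\eqref{eq:linearbc} and $\mathcal Bv=0$, the operator
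$-\partial_\theta^2$ is positive and self-adjoint, with compact resolvent. Its
eigenvalues $\mu^2$ are given by $\tan^2\mu\omega=\tan^2\omega$. So an
orthogonal basis of eigenfunctions is
\[
  \varphi^j=\Big(\frac{\cos\mu_j(\omega-\theta)}{\cos\omega},
  \frac{\sin\mu_j(\omega-\theta)}{\sin\omega}\Big),\qquad
  \mu_j=1+\frac{j\pi}{\omega},\quad j\in\ZZ.
\]
These are uniformly bounded, with $\langle\varphi^j,\varphi^j\rangle=\omega$ and
$\varphi^0=\varphi$. Since $\omega<\pi/5$, we have $|\mu_j|>4$ for $j\ne0$.

After integration by parts, the equation for $j=0$ holds identically. For
$j\ne0$, the coefficient $y_j=\langle w,\varphi^j\rangle$ must satisfy
\[
  y_j''-2y_j'+(1-\mu_j^2)y_j=G_j:=\langle G,\varphi^j\rangle+(-1)^jg.
\]
The only bounded solution is
\[
  y_j(t)=-\frac{1}{2|\mu_j|}\int_\RR e^{t-\tau-|\mu_j||t-\tau|}G_j(\tau)\,d\tau.
\]
As $\varpi(\tau)\le e^{|t-\tau|}\varpi(t)$, we get $y_j=O(\mu_j^{-2}\varpi)$ and
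$y_j'=O(|\mu_j|^{-1}\varpi)$. So $w=\omega^{-1}\sum_{j\ne0}y_j\varphi^j$
converges uniformly and in $H^1_{\mathrm{loc}}$. It is a weak solution, and it is
$O(\varpi)$.

At $\theta=0$, the function $w_1-w_2$ satisfies a Dirichlet condition and
$m_1w_1+m_2w_2$ a Neumann condition. At $\theta=\omega$, the conditions are
already decoupled. The local regularity theory and Schauder estimates for scalar
equations~\cite{gt} now give the bound on $\|w\|_{k,t}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Put
\[
  c=\frac{3}{2\sqrt5\,\omega},\qquad \bar s(t)=\frac{2}{ct},
\]
so that $-2\bar s'=c\bar s^2$. For constants $\Lambda$ and $T\ge\Lambda$ to be
chosen, let $\mathcal K$ be the set of pairs $(s,w)$, defined for $t\ge T$, such
that
\[
  \tfrac12\bar s\le s\le2\bar s,\qquad
  \|s'\|_{k-1,t}\le\Lambda t^{-2},\qquad\|w\|_{k,t}\le\Lambda t^{-2}.
\]
It is convex, compact in $C^2_{\mathrm{loc}}$, and non-empty for large $\Lambda$.

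Let $(s,w)\in\mathcal K$ and $v=-s\varphi+w$. If $s$ were constant and $w=0$, we
would have $\mathcal N(v)=0$ and $\mathcal N_0(v)=R(s)$. The actual jet of $v$
differs from this frozen jet by $O(\Lambda t^{-2})$, and the differentials of
$\mathcal N$ and $\mathcal N_0$ are $O(t^{-1})$ between the two. Hence
\[
  \|\mathcal N(v)\|_{k-2,t}+\|\mathcal N_0(v)-R(s)\|_{k-1,t}
  \le M(\Lambda)\,t^{-3},
\]
where $M(\Lambda)$ denotes constants independent of $T$. By~\eqref{eq:force},
\[
  \frac{\langle\mathcal N(v),\varphi\rangle+\mathcal N_0(v)}{\omega}=cs^2+H,
  \qquad\|H\|_{k-2,t}\le M(\Lambda)\,t^{-3}.
\]
We define a new pair $(\tilde s,\tilde w)$ in two steps.

\emph{The function $\tilde w$.} Let $\chi(t)$ be a translate of a fixed cut-off,
equal to $0$ for $t\le T$ and to $1$ for $t\ge T+1$. Let $\tilde w$ be given by
Lemma~\ref{lem:linear} with $G=-\chi\mathcal N(v)$ and $g=-\chi\mathcal N_0(v)$.
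If $T$ is large in terms of $\Lambda$, then $\|\tilde w\|_{k,t}\le M_1t^{-2}$
for $t\ge T$, with $M_1$ independent of $\Lambda$.

\emph{The function $\tilde s$.} We solve
\begin{equation}\label{eq:ode}
  \tilde s''-2\tilde s'-c\tilde s^2=H,\qquad\tilde s(T)=\bar s(T).
\end{equation}
On $\lambda\bar s$, the left-hand side equals
$c(\lambda-\lambda^2)\bar s^2+O(t^{-3})$. So for large $T$, the function
$\frac12\bar s$ is a subsolution and $2\bar s$ is a supersolution. Solving on
bounded intervals and passing to the limit, we obtain a solution between them.
It is unique there by the maximum principle, because the difference $d$ of two
solutions vanishes at $T$ and at infinity, and $d''-2d'$ is a positive multiple
of $d$. Since $\tilde s$ is bounded,
\begin{equation}\label{eq:sprime}
  \tilde s'(t)=-\int_t^\infty e^{2(t-\tau)}\big(c\tilde s^2+H\big)(\tau)\,d\tau.
\end{equation}
Together with~\eqref{eq:ode}, this gives $\|\tilde s'\|_{k-1,t}\le M_2t^{-2}$ for
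large $T$, with $M_2$ independent of $\Lambda$.

Choose $\Lambda\ge\max(M_1,M_2)$ large, and then $T$ large. The map
$(s,w)\mapsto(\tilde s,\tilde w)$ sends $\mathcal K$ to itself. It is continuous:
if a sequence converges in $\mathcal K$, then every limit point of its image
solves the limiting problems, whose solutions are unique. By the
Schauder--Tychonoff Fixed Point Theorem, it has a fixed point $(s,w)$.

For $t\ge T+1$, this fixed point satisfies
\[
  Lw=-\mathcal N(v)+(s''-2s')\varphi,\qquad\mathcal Bw=-\mathcal N_0(v).
\]
Since $L(s\varphi)=(s''-2s')\varphi$ and $\mathcal B\varphi=0$, the function
$v=-s\varphi+w$ solves the system. Finally, \eqref{eq:sprime} gives
$s'=-\frac c2s^2+O(t^{-3})$. So $-s'\asymp t^{-2}$ and
$(1/s)'=\frac c2+O(t^{-1})$. Integrating, we obtain
$s=\bar s+O(t^{-2}\log t)$, as claimed.
\end{proof}

\end{document}
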